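\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\so}{SO(2)}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Growth of closed geodesics]{Almost Linear Growth of the Number of Closed
Geodesics of an Arbitrary Riemannian Metric}
\author{Claude}
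\date{Autonomous unpublished manuscript}
\keywords{Closed geodesics; counting function; $\so$-equivariant cohomology;
isotropy groups}
\subjclass[2020]{Primary: 53C22; Secondary: 58E10, 55N91.}

\begin{abstract}
We study the number $N(T)$ of prime closed geodesics of length at most $T$ on a
closed manifold of dimension at least four with finite fundamental group. We
prove that for every Riemannian metric the reciprocals of their lengths have an
infinite sum. Hence $N(T)\ge T/(\log T)^{1+\varepsilon}$ for arbitrarily large
$T$. No nondegeneracy or curvature condition is imposed. The proof uses
$\so$-equivariant cohomology modulo a large prime.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected smooth Riemannian manifold of dimension $n$, and
consider the autonomous second order system
\begin{equation}\label{sys}
\begin{cases}
\nabla_{\dot\gamma}\dot\gamma=0,\\
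\gamma(0)=\gamma(1),\\
\dot\gamma(0)=\dot\gamma(1).
\end{cases}
\end{equation}
Its non-stationary solutions are the closed geodesics. Let $\cP$ be the set of
prime closed geodesics, taken up to shift and reversal of time. Write $\ell(c)$
for the length of $c$ and put $N(T)=\#\{c\in\cP:\ell(c)\le T\}$.

We are concerned with the problem of finding a lower bound for the growth of
$N(T)$ which holds for every metric. We prove that if $n\ge4$ and $\pi_1(M)$ is
finite, then
\begin{equation}\label{main}
\sum_{c\in\cP}\frac1{\ell(c)}=\infty .
\end{equation}
In particular $\limsup_{T\to\infty}\log N(T)/\log T\ge1$.

The existence of infinitely many closed geodesics has a long history. For simply
connected manifolds whose rational cohomology needs at least two generators it
follows from the theorems of Gromoll and Meyer \cite{GM} and of
Vigu\'e-Poirrier and Sullivan \cite{VS}. For $S^2$ it is due to Bangert \cite{Ba}
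and Franks \cite{Fr}. The recent preprints of OpenAI \cite{OAI} and of Chen, Deng
and Zhang \cite{CDZ} treat all metrics on spheres and on the other compact rank
one symmetric spaces. These theorems are qualitative, and we do not use
\cite{OAI,CDZ}.

Much less is known about growth. The estimates of Gromov \cite{Gr} and of
Ballmann and Ziller \cite{BZ} require all closed geodesics to be nondegenerate,
and they give no growth on spheres. For arbitrary metrics, a bound
$N(T)\ge{\rm const}\cdot T/\log T$ was proved by Hingston \cite{Hi} on $S^2$, and
by Bangert and Hingston \cite{BH} when $\pi_1(M)=\bZ$. To our knowledge, no rate
of growth valid for all metrics was known on any simply connected manifold of
dimension at least four. Our result has two limitations. It bounds $N(T)$ along a
sequence $T\to\infty$ rather than for all large $T$, and it does not cover $S^3$,
see Example \ref{ex3}.

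The proof has a loose parallel in Fura and Rybicki \cite{FR}. Non-stationary
orbits contribute nothing to the Leray--Schauder degree, but they are detected by
an $\so$-equivariant degree which separates the isotropy groups $\bZ_k$. In
\cite{FR} this degree is computed from a model at infinity, and a mismatch
between the two ends of an interval forces an unbounded set of solutions. We
work with length as the parameter, and with equivariant cohomology modulo a large
prime $p$. The resulting index $g_p(t)$ measures how far the loops shorter than
$t$ are from a model of the whole loop space. Restriction to the $\bZ_p$-fixed
loops gives $g_p(t)\ge g_p(t/p)$ for most $t$. If \eqref{main} fails, time
reversal makes this inequality strict on a set of positive density, although
$g_p$ is bounded on most of the half-line. This is a contradiction.

Several ideas are borrowed. Playing the Smith inequality against a bound on
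the lifetime of homology classes is the method of Shelukhin \cite{Sh} and, for
Reeb flows, of \c{C}ineli, Ginzburg and G\"urel \cite{CGG}. Theorem \ref{res}(a)
is a version of the resonance theorem of Hingston and Rademacher \cite{HR}; see
also Cieliebak, Oancea and Shelukhin \cite{COS}. In its proof we cut paths as
Goresky and Hingston \cite{GH} do, and we resplice pairs of paths as in the
bracket of Massuyeau and Turaev \cite{MT}.

Section \ref{prelim} collects the facts about loop spaces that we need. In
Section \ref{abstract} we estimate the levels at which homology classes appear
and disappear, define the index, and prove its two properties, Theorems
\ref{mono} and \ref{jump}. The main result, Theorem \ref{thm}, is proved in
Section \ref{results}, where it is also extended to linear fundamental groups.
Section \ref{examples} contains three examples.

\section{Preliminaries}\label{prelim}

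In this section and the next, $M$ is simply connected and $N(T)<\infty$ for every
$T$. Coefficients are taken in a field $\bF$.

Put $\Lambda=H^1(\bR/\bZ,M)$, $E(\gamma)=\int_0^1|\dot\gamma|^2$ and
$\Lambda^t=\{E<t^2\}$, and let $L$ denote length. The group $O(2)$ acts on
$\Lambda$ by shifts and by the reversal $r$. The numbers $m\ell(c)$, with $m\ge1$
and $c\in\cP$, are called \emph{levels}. They form a closed discrete set
$\Sigma$. All other positive numbers are \emph{regular}.

The inclusion $\Lambda^t\subset\{L<t\}$ is a weak homotopy equivalence, and the
same holds for paths with fixed ends. Indeed, a compact family can be deformed to
geodesic polygons, with sides of lengths $l_i$, without increasing $L$ or $E$.
Now move the durations $\tau_i$ of the sides linearly until they are proportional
to $l_i+\delta$, with $\delta>0$ small. The energy $\sum l_i^2/\tau_i$ is convex
in $\tau$ and ends below $t^2$.

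\begin{Theorem}[\cite{Bo,GM}, see also \cite{Ch,Kl}]\label{morse}
Let $a<b$ be regular and let $c\in\cP$.
\begin{enumerate}
\item If $(a,b)$ contains no level, then $\Lambda^a\subset\Lambda^b$ is an
equivariant homotopy equivalence. For small $t$ we have $\Lambda^t\simeq M$.
\item If $(a,b)$ contains exactly one level, then $H^*(\Lambda^b,\Lambda^a)$ is
the direct sum of the local groups of the critical $\so$-orbits on that level,
and $r$ permutes the summands as it permutes the orbits. The same holds for the
Borel cohomology $H^*_{\so}$.
\item The local group of the orbit of $c^m$ vanishes outside the degrees
$\ind c^m,\dots,\ind c^m+2n-1$. Its dimension is at most a number $B(c)$
independent of $m$ and $\bF$.
\item Either $\ind c^m=0$ for all $m$, or $\ind c^m-m\hat\imath$ is bounded for
some $\hat\imath>0$.
\end{enumerate}
\end{Theorem}

The bound $B(c)$ is independent of the field for the following reason. In
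\cite{GM} the iterates of $c$ are reduced to finitely many isolated critical
points of functions of finitely many variables, and a Morse perturbation bounds
the local homology of such a point over all fields at once. Note also that
\emph{$r$ fixes no non-stationary critical orbit}, because
$c(\theta-\tau)\equiv c(\tau)$ would give $\dot c(\theta/2)=0$.

\begin{Theorem}[\cite{Gr}]\label{gromov}
There is $C_G$ such that $H_j(\Lambda^{C_Gj})\to H_j(\Lambda)$ is onto for all
$j\ge1$.
\end{Theorem}

We call $M$ \emph{monogenic} if $H^*(M;\bQ)=\bQ[x]/(x^{h+1})$ for some $x$ and
$h$. The next lemma is what the argument of \cite{VS} gives. We repeat it because
we need more than unboundedness.

\begin{Lemma}\label{vs}
If $M$ is not monogenic, there is an integer $C_0$ such that the rational Betti
numbers of $\Lambda$ satisfy $b_j+\dots+b_{j+C_0}\to\infty$ as $j\to\infty$.
\end{Lemma}

\begin{proof}
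We use two facts from \cite{VS}. The minimal model of $M$ has at least two odd
generators. A model $\mathcal L$ of $\Lambda$ is obtained by adding, for each
generator $v$, a generator $\bar v$ of degree $|v|-1$ with
$d\bar v=-\overline{dv}$, the bar being extended as a derivation.

Order the generators by degree. Let $y_1,y_2$ be the first two odd ones and
$x_1,\dots,x_k$ the even ones preceding $y_2$. Then $dy_1,dy_2$ are decomposable
polynomials in the $x_i$, and $dx_i=y_1R_i(x_1,\dots,x_{i-1})$ with $R_i(0)=0$.
Put $\mathcal L_i=\mathcal L/(x_1,\dots,x_i)$. The elements
$\bar x_1\cdots\bar x_k\bar y_1^a\bar y_2^b$ are cocycles of $\mathcal L_k$. They
are independent in cohomology, since they remain independent modulo all unbarred
generators, where the differential is zero. So the Betti numbers of
$\mathcal L_k$ tend to infinity along an arithmetic progression.

Finally, $x_i$ is a cocycle and not a zero divisor in $\mathcal L_{i-1}$. Hence
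$b_j(\mathcal L_i)\le b_j(\mathcal L_{i-1})+b_{j+1-|x_i|}(\mathcal L_{i-1})$, and
the lemma follows.
\end{proof}

For the rest of this section and the next, $\bF=\bF_p$ with $p$ an odd prime. For
an $O(2)$-space $X$ let $\cC(X)$ be the singular cochain complex of
$X\times_{\so}EO(2)$. It carries the involution $r$. Choose a cocycle $u$ with
$ru=-u$ representing a generator of $H^2(B\so)$, and let it act on $\cC(X)$ by
left multiplication.

By a \emph{module} we mean a differential graded $\bF[u]$-module with an
involution $r$ which commutes with $d$ and anticommutes with $u$. Maps of modules
commute with $r$. For a module $V$, let $\overline V$ be the mapping cone of
multiplication by $u$. By the Gysin sequence, $H(\overline{\cC(X)})=H^*(X)$
naturally in $X$. If $H(V)$ is bounded below and $H(\overline V)$ has finite
dimension, then $H(V)$ is finitely generated over $\bF[u]$ and
\begin{equation}\label{rank}
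\dim H(\overline V)=\rk H(V)+2\cdot\#\{\text{cyclic torsion summands of }H(V)\}.
\end{equation}
The functor $A\mapsto\widehat A=A/(u-1)A$ from graded $\bF[u]$-modules to
$\bZ_2$-graded vector spaces is exact, and $\dim\widehat A=\rk A$.

\begin{Theorem}[Localization, {\cite[Ch.~III]{tD}}]\label{loc}
For regular $t$ there is an isomorphism
$\widehat{H^*_{\so}(\Lambda^t)}\cong H^*(\Lambda^{t/p})$ of $\bZ_2$-graded spaces.
It commutes with restrictions, and it takes classes which extend to $\Lambda$ to
classes which extend to $\Lambda$.
\end{Theorem}

We recall how this form is obtained. By the Leray--Hirsch theorem,
$H^*_{\so}(X)=H^*_{\bZ_p}(X)/(v)$, where $v$ generates $H^1(B\bZ_p)$. So
$H^*_{\so}(X)=H^*(X)\otimes\bF[u]$, naturally, whenever $\bZ_p$ acts trivially.
The $\bZ_p$-fixed sets of $\Lambda^t$ and $\Lambda$ are copies of $\Lambda^{t/p}$
and $\Lambda$. Moreover, $\Lambda^t$ has the $\bZ_p$-homotopy type of a compact
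manifold of geodesic polygons, so restriction to its fixed set is an isomorphism
in large degrees.

Now let $M$ be monogenic with $|x|=d$. Then $n=dh$, and $h=1$ if $d$ is odd.
Define the set $\cW$ of \emph{weights} and their degrees by
\[
\begin{array}{lll}
\cW=\{m\ge1\}, & j_m=m(d-1), & d\text{ odd},\\[2pt]
\cW=\{m\ge1:(h+1)\nmid m\},\quad & j_m=md-2\lfloor m/(h+1)\rfloor-1,\quad
& d\text{ even}.
\end{array}
\]
The numbers $j_m$ increase strictly, have the same parity, and satisfy $j_m\ge m$.

\begin{Lemma}\label{model}
Let $M$ be monogenic, $n\ge4$, and let $p$ be large.
\begin{enumerate}
\item There is a quasi-isomorphism of modules
$W=\bF[u]\oplus\bigoplus_{m\in\cW}W_m\to\cC(\Lambda)$. Here $W_m$ is free on
eigenvectors $f_m,e_m$ of $r$, of degrees $j_m$ and $j_m+1$, with
\[
df_m=0,\qquad de_m=\kappa_muf_m,\qquad \kappa_m\ne0\ \text{ if }\ p\nmid m.
\]
\item Write $rf_m=\epsilon_mf_m$ with $\epsilon_m=\pm1$. Call $m$
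\emph{essential} if there is no weight $m'$ with $j_{m'}=j_m+2$ and
$\epsilon_{m'}=-\epsilon_m$. The degrees $j_m$ of the essential weights form an
infinite sequence which starts at $d-1$ and has gaps at most $2n$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) For large $p$ we have $p\nmid h+1$ and $H^*(M)=A:=\bF[x]/(x^{h+1})$. Take
normalized cochains on the singular simplices of $M$ with all vertices at one
point. Divide by the acyclic ideal spanned by all cochains of degree $>n$ and a
complement of the cocycles in degree $n$. Sending $x$ to a representing cocycle
gives a quasi-isomorphism of algebras from $A$ to the quotient. Jones' theorem
\cite{Jo} identifies the $\bF[u]$-module $H^*_{\so}(\Lambda)$ with the negative
cyclic homology of the cochain algebra, and hence with that of $A$.

The cyclic complex of $A$ splits according to the total number $m$ of factors
$x$. For $d$ even, the Hochschild homology is computed by the periodic complex
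\[
A\xleftarrow{\ 0\ }A\xleftarrow{(h+1)x^h}A\xleftarrow{\ 0\ }\cdots .
\]
For $d$ odd, the normalized Hochschild complex has zero differential. In both
cases the part with $m\ge1$ factors has one class in each of the degrees
$j_m,j_m+1$ if $m\in\cW$, and none otherwise. The Euler derivation of $A$ acts on
this part as multiplication by $m$. By the Cartan formula \cite[\S4.1]{Lo} it is
a commutator with Connes' operator, which is therefore nonzero on this part when
$p\nmid m$. Thus $H^*_{\so}(\Lambda)\cong H(W)$ over $\bF[u]$.

The torsion submodule has dimension at most one in each degree, so its generators
are eigenvectors of $r$. Since $p$ is odd, the free generators can be chosen to
be eigenvectors too. For the same reason we may choose eigenvectors as
representing cocycles, and as primitives of the exact cocycles $uf_m$. This
defines the required map.

(2) Since $n\ge4$, we have $d\ne3$. If $d\ge4$, consecutive degrees $j_m$ differ
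by at least $4$ and at most $2n$, so all weights are essential.

If $d=2$, then $h\ge2$. The rational cohomology of $\Lambda$ has the basis $1$,
$x^i\bar x\bar y^k$, $x^{i+1}\bar y^k+(\cdots)$, with $0\le i<h$ and $k\ge0$,
where $dy=x^{h+1}$ \cite{VS}. Its Betti numbers agree with those modulo $p$, so
there is no $p$-torsion and the signs $\epsilon_m$ can be computed over $\bQ$.
The class $x$ is pulled back by $\gamma\mapsto\gamma(0)$ and is $r$-invariant.
Hence $\bar x\bar y^k$ and $x\bar x\bar y^k$ have the same sign. So every weight
$m=1+k(h+1)$ is essential, and its degree is $1+kn$.
\end{proof}

In particular, $H^*(\Lambda)=W/uW$ has the basis $1,f_m,e_m$, and these classes
have pairwise distinct degrees.

\section{Abstract results}\label{abstract}

In this section $p$ is a sufficiently large prime. A \emph{constant} may depend
on the manifolds and their metrics, but never on $p$, on $t$ or on a degree. For
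a space $X$ of $H^1$-paths we write $X^t=\{L<t\}$.

\begin{Definition}
The space $X$ is \emph{resonant with slope} $\alpha=\alpha(p)$ if there is a
constant $C$ such that $1/C\le\alpha\le C$ and, for all $t$,
\begin{enumerate}
\item[\bf(r1)] $H_j(X^t)\to H_j(X^{t+C})$ is zero for $j\ge\alpha t+C$,
\item[\bf(r2)] $H_j(X,X^t)\to H_j(X,X^{t+C})$ is zero for $j\le\alpha t-C$.
\end{enumerate}
\end{Definition}

We say that $Y$ \emph{dominates} $X$ if there are maps $X\to Y\to X$ and a
homotopy from their composition to the identity, all of which increase length by
at most a constant. Resonance then passes from $Y$ to $X$, with the same slope.

For a closed connected Riemannian manifold $S$, let $P(q,q')$ be the space of
paths from $q$ to $q'$, and let $\Omega S$ be the based loop space. All these
spaces dominate each other.

\begin{Lemma}\label{glue}
Let $B$ be a closed manifold and $f:B\to S\times S$ a smooth map. If $\Omega S$
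is resonant, then $P_f=\{(b,\gamma):\gamma\in P(f(b))\}$ is resonant with the
same slope.
\end{Lemma}

\begin{proof}
Cover $B$ by finitely many small convex balls. The part of $P_f$ over a nonempty
intersection of these balls is dominated by $\Omega S$. To see this, contract the
intersection along geodesic segments and attach their images under $f$ to the
ends of $\gamma$.

By induction it is enough to show that if open sets $U$, $V$ and $U\cap V$ are
resonant with one slope, then so is $U\cup V$. Use the Mayer--Vietoris sequence,
absolute for (r1) and relative for (r2). After one increase of $t$ by a constant,
the image of a given class under the connecting map vanishes. The class then
comes from $U$ and $V$, and it vanishes after a second increase.
\end{proof}

\begin{Lemma}\label{sphere}
Let $S$ be a simply connected rational homology sphere of odd dimension
$D+1\ge3$. Then $\Omega S$ is resonant.
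\end{Lemma}

\begin{proof}
Choose a smooth map $\phi:S^{D+1}\to S$ of nonzero degree. For large $p$, both
$\phi$ and $\Omega\phi$ are homology isomorphisms. So $H_*(\Omega S)=\bF[\Theta]$,
where $\Theta$ is the class of the adjoint family $S^D\to\Omega S$. Fix distinct
points $q_0,\dots,q_3$, with $q_0$ the base point and $q_2$ a regular value of
$\phi$. Fix $\rho>0$ smaller than their mutual distances and than the injectivity
radius. We also write $\Theta^k$ for the corresponding class in any $P(q_i,q_j)$.

Let $c_k$ be the infimum of those $t$ for which $\Theta^k$ comes from
$(\Omega S)^t$. Concatenation gives $c_{k+l}\le c_k+c_l$, so $\sigma=\lim c_k/k$
exists and is at most a constant. A geodesic of length less than $t$ has index at
most ${\rm const}\cdot(t+1)$. By Morse theory for a pair of nonconjugate points,
$\sigma$ is therefore at least a positive constant.

We use the following construction twice. Let $K$ be closed in $Y$, let $U$ be an
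open neighbourhood of $K$, let $\xi\in H^*(U,U\setminus K)$, and let $O:U\to X$
be continuous. By excision, $z\mapsto O_*(\xi\cap z)$ is a map
$H_*(Y,Y\setminus K)\to H_*(X)$. It is natural in all the data.

\smallskip
\emph{Step 1: $|c_k-\sigma k|$ is at most a constant.}
Suppose that $\Theta^k$ does not come from $P^b(q_2,q_1)$. Then there is
$\omega\in H^{kD}(P(q_2,q_1),P^b(q_2,q_1))$ with
$\langle\omega,\Theta^k\rangle=1$.

Let $Y=P^a(q_0,q_1)\times[0,1]$. Where $\dist(\gamma(\lambda),q_2)<\rho$, cut
$\gamma$ at time $\lambda$ and join both new ends to $q_2$ by the minimal
segment. This gives $\gamma'\in P(q_0,q_2)$ and $\gamma''\in P(q_2,q_1)$. Put
\[
K=\{\gamma(\lambda)=q_2,\ L(\gamma'')\ge b\},\qquad
U=\{\dist(\gamma(\lambda),q_2)<\rho,\ L(\gamma')<a-b\}.
\]
Let $\xi$ be the product of the pull-back of the orientation class of
$(S,S\setminus\{q_2\})$ by $\gamma(\lambda)$ and the pull-back of $\omega$ by
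$\gamma''$. Taking $O=\gamma'$ and $z=\theta\times[0,1]$, we obtain a map
\[
\vee_\omega:H_j(P^a(q_0,q_1))\longrightarrow H_{j-(k+1)D}(P^{a-b}(q_0,q_2)).
\]

If the length bounds are dropped, this map depends only on the absolute class of
$\omega$, and it is easily computed. Represent $\Theta^m$ by $m$ copies of the
adjoint family followed by a fixed path missing $q_2$. Split $[0,1]$ at the
junctions, which also miss $q_2$. The $i$-th family passes through $q_2$
algebraically $\pm\deg\phi$ times, and so contributes
$\pm\deg\phi\,\langle\omega,\Theta^{m-i}\rangle\Theta^{i-1}$. Hence
\begin{equation}\label{cut}
\vee_\omega\Theta^{k+l+1}=\pm\deg\phi\cdot\Theta^l\ne0 .
\end{equation}

Taking $b=c_k-{\rm const}$ and $a=c_{k+l+1}+{\rm const}$, we get
$c_k+c_l\le c_{k+l+1}+{\rm const}$. Together with subadditivity this gives
$|c_{k+l}-c_k-c_l|\le{\rm const}$, which implies the claim.

\smallskip
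\emph{Step 2: a class $y\in H_*(P^t(q_2,q_3))$ which vanishes in $P(q_2,q_3)$
already vanishes in $P^{t+{\rm const}}(q_2,q_3)$.}
By Step 1 there is a constant $C_1$ with the following property. For every $t>0$
we can choose $k$, a class $\omega$ as above with $b=t$, and a class
$\theta\in H_{(k+1)D}(P^{t+C_1}(q_0,q_1))$ representing $\Theta^{k+1}$. Put
\[
Y=P^{t+C_1}(q_0,q_1)\times P^t(q_2,q_3)\times[0,1]^2\ \ni\
(\gamma,\beta,\lambda,\mu).
\]
On the open set $Y_\rho=\{\dist(\gamma(\lambda),\beta(\mu))<\rho\}$ let $\delta$
be the minimal segment from $\gamma(\lambda)$ to $\beta(\mu)$, and define
\[
O=\gamma|_{[0,\lambda]}*\delta*\beta|_{[\mu,1]}\in P(q_0,q_3),\qquad
I=\beta|_{[0,\mu]}*\delta^{-1}*\gamma|_{[\lambda,1]}\in P(q_2,q_1).
\]
Let $K=\{\gamma(\lambda)=\beta(\mu),\ L(I)\ge t\}$. On $K$ we have
$L(O)=L(\gamma)+L(\beta)-L(I)<t+C_1$. So $U=Y_\rho\cap\{L(O)<t+C_1+\rho\}$ is a
neighbourhood of $K$. Let $\xi$ be the product of the pulled back Thom class of
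the diagonal of $S\times S$ and of $I^*\omega$.

The four corners of the square miss $K$, because the points $q_i$ are distinct.
So the four oriented sides define classes $\theta\times y\times[\text{side}]$ in
$H_*(Y,Y\setminus K)$, and their sum is zero. We compute their images in
$H_*(P^{t+C_1+\rho}(q_0,q_3))$.
\begin{itemize}
\item \emph{The side $\lambda=1$.} If $\gamma(1)=\beta(\mu)$, then
$L(I)\le L(\beta)<t$. So this side misses $K$, and its image is zero.
\item \emph{The side $\mu=1$.} Here $L(O)<t+C_1+\rho$ on all of $Y_\rho$,
whatever the length of $\beta$. So we may replace $\omega$ by its absolute class
and let $\beta$ range over $P(q_2,q_3)$. Since $y$ vanishes there, the image is
zero.
\item \emph{The side $\lambda=0$.} Here $L(O)<t+\rho$ on all of $Y_\rho$, so we
may again use the absolute class of $\omega$. Neither $O$ nor the Thom class
depends on $\gamma$. The image therefore involves $\theta$ only through the slant
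product of $I^*\omega$ with $\theta$. This is zero, since
$\deg\omega<\deg\theta$.
\item \emph{The side $\mu=0$.} Here $\xi$ does not depend on $\beta$, and up to
reparametrization $I=\gamma''$ and $O=\gamma'*\beta$. The image is
$\pm(\vee_\omega\theta)*y$, where $\vee_\omega\theta\in H_0(P^{C_1}(q_0,q_2))$.
\end{itemize}
Thus $(\vee_\omega\theta)*y=0$ in $P^{t+C_1+\rho}(q_0,q_3)$.

Every path in $P^{C_1}(q_0,q_2)$ can be shortened into a fixed compact set of
geodesic polygons, and $P(q_0,q_2)$ is connected. So $P^{C_1}(q_0,q_2)$ lies in
one path component of $P^{C_2}(q_0,q_2)$, for some constant $C_2$. There, by
\eqref{cut}, $\vee_\omega\theta$ is a nonzero multiple of the class of a single
path. Concatenating with the inverse of this path proves Step 2.

\smallskip
\emph{Step 3.} Put $\alpha=D/\sigma$. By Step 1, the map
$H_j((\Omega S)^t)\to H_j(\Omega S)$ is zero for $j\ge\alpha t+{\rm const}$ and
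onto for $j\le\alpha t-{\rm const}$. The first fact and Step 2 give (r1). For
(r2), Step 2 shows that the boundary of a relative class vanishes after $t$ is
increased by a constant. The class then comes from $H_j(\Omega S)$, and it is
zero by the second fact.
\end{proof}

\begin{Theorem}\label{res}
Let $M$ be monogenic. There is a constant $C$ such that for every large $p$ there
is $\alpha\in[1/C,C]$ with the following properties for all $t>0$.
\begin{enumerate}
\item[(a)] The restriction $H^j(\Lambda)\to H^j(\Lambda^t)$ is injective for
$j\le\alpha t-C$ and zero for $j\ge\alpha t+C$.
\item[(b)] A class in $H_*(\Lambda^t)$ which vanishes in $\Lambda$ vanishes in
$\Lambda^{t+C}$.
\end{enumerate}
\end{Theorem}

\begin{proof}
We first show that $\Omega M$ is resonant. For $d$ odd this is Lemma
\ref{sphere}.

Let $d$ be even. On a finite complex, some positive multiple of any integral
class of degree $d$ is the Euler class of an oriented vector bundle of rank $d$
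\cite[Lemma B.1]{BK}. Take such a bundle over $M$ whose rational Euler class is
nonzero. If $d=2$, take the Euler class to be a generator of $H^2(M;\bZ)$. Its
sphere bundle $\pi:S\to M$ is a rational homology sphere of dimension $n+d-1$ by
the Gysin sequence, and it is simply connected by the homotopy sequence. Give $S$
a metric for which $\pi$ is a Riemannian submersion.

Fix a fibre $B$ and a point $q\in B$, and put $f(b)=(q,b)$. By Lemmas \ref{glue}
and \ref{sphere}, $P_f$ is resonant. Horizontal lifting and projection do not
increase length, so $P_f$ dominates $\Omega M$. Hence $\Omega M$ is resonant.

Now Lemma \ref{glue}, applied to the diagonal $M\to M\times M$, shows that
$\Lambda$ is resonant. This gives (a) after $C$ is enlarged. For a class of
degree $j\ge\alpha t+C$, statement (b) is (r1). If $j<\alpha t+C$, put
$t'=t+(2C+1)/\alpha$. In $\Lambda^{t'}$ the class is the boundary of an element
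of $H_{j+1}(\Lambda,\Lambda^{t'})$, to which (r2) applies.
\end{proof}

For the rest of this section $M$ is monogenic, $n\ge4$, and $C,\alpha$ are as in
Theorem \ref{res}.

\begin{Definition}
For regular $t$ let $J^t$ be the image of $H^*(\Lambda)\to H^*(\Lambda^t)$, and
let $\chi(J^t)$ be its Euler characteristic. The \emph{index} at $t$ is
\[
g_p(t)=\dim\big(H^*(\Lambda^t)/J^t\big)+|\chi(J^t)-1| .
\]
The \emph{exceptional set} is
\[
X_p=p\Sigma\ \cup\ \{t:|j_m-\alpha t|\le C+1\text{ for some }m\in\cW
\text{ divisible by }p\}.
\]
\end{Definition}

The index is constant between consecutive levels. Note that $t/p$ is regular
whenever $t$ is.

\begin{Lemma}\label{upper}
For regular $t$, the index $g_p(t)$ is at most $C+2$ plus the sum of the
dimensions of the local groups of all critical orbits with levels in $[t,t+C]$.
\end{Lemma}

\begin{proof}
The space $H^*(\Lambda^t)/J^t$ is dual to the kernel of
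$H_*(\Lambda^t)\to H_*(\Lambda)$. By Theorem \ref{res}(b), this kernel is a
quotient of $H_*(\Lambda^{t'},\Lambda^t)$ for any $t'\ge t+C$, and Theorem
\ref{morse} applies. By Theorem \ref{res}(a), the contributions of $f_m$ and
$e_m$ to $\chi(J^t)$ cancel unless $|j_m-\alpha t|\le C+1$. There are at most
$C+2$ such weights.
\end{proof}

For regular $t$, let $\cW(t)$ be the finite set of weights $m$ for which $f_m$ is
nonzero in $H^*(\Lambda^t)$. It increases with $t$. Define the modules
\[
W(t)=\bF[u]\oplus\bigoplus_{m\in\cW(t)}W_m,\qquad
Z(t)=\operatorname{cone}\big(W(t)\to\cC(\Lambda^t)\big).
\]

\begin{Theorem}\label{mono}
If $t\notin X_p$ is regular, then $g_p(t)\ge g_p(t/p)$. If equality holds, then
$H(Z(t))$ is a free $\bF[u]$-module of rank $g_p(t)$.
\end{Theorem}

\begin{proof}
By \eqref{rank} it suffices to prove
\[
\dim H(\overline{Z(t)})=g_p(t)\qquad\text{and}\qquad \rk H(Z(t))\ge g_p(t/p).
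\]

Let $m\in\cW(t)$. We claim that $e_m$ is nonzero in $H^*(\Lambda^t)$. If
$p\nmid m$, this holds because the natural operator
$H(\overline V)\to H(V)\to H(\overline V)$ of degree $-1$ sends $e_m$ to
$\pm\kappa_mf_m$. If $p\mid m$, then $j_m<\alpha t+C$ and $t\notin X_p$. So
$j_m+1<\alpha t-C$, and Theorem \ref{res}(a) applies.

Hence $H(\overline{W(t)})$ injects into $J^t$. Its image has Euler characteristic
$1$. A complement is spanned by some of the classes $e_m$, which all have the
same parity. So this complement has dimension $|\chi(J^t)-1|$, and the first
formula follows.

Next put $A=\widehat{H(W(t))}$. Each $W_m$ contributes to $A$ either nothing or
one class of each parity, so $\chi(A)=1$. By Theorem \ref{loc},
$\rk H(Z(t))=\dim\ker\iota+\dim\operatorname{coker}\iota$ for a parity-preserving
map $\iota:A\to H^*(\Lambda^{t/p})$ with image in $J^{t/p}$. Since
\[
\dim\ker\iota+\dim\big(J^{t/p}/\iota(A)\big)\ge|\chi(J^{t/p})-\chi(A)|,
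\]
the second formula follows.
\end{proof}

The next theorem says that equality cannot persist over a long interval. This is
where time reversal is used.

\begin{Theorem}\label{jump}
Let $K\ge0$ be an integer and put $R=C\,(2C+4n(K+1))$. Suppose that $a$ and
$b=a+R$ are regular, that $[a,b]\cap X_p=\emptyset$, and that $g_p(a/p)\le K$.
Then $g_p(t)>g_p(t/p)=g_p(a/p)$ for some regular $t\in[a,b]$.
\end{Theorem}

\begin{proof}
The interval $[a/p,b/p]$ contains no level, so $g_p(t/p)$ is constant on $[a,b]$.
Suppose that the assertion is false. By Theorem \ref{mono}, $H(Z(t))$ is then
free of rank at most $K$ for all regular $t\in[a,b]$.

For a graded space $A$ on which $r$ has eigenspaces $A^j_\pm$, put
\[
\ch A=\sum_j(\dim A^j_+-\dim A^j_-)s^j .
\]
This series has integer coefficients and is additive in exact sequences. Since
$ru=-ur$,
\[
\ch H(Z(t))=\frac{P_t(s)}{1+s^2},
\]
where $P_t$ is a Laurent polynomial with at most $K$ nonzero coefficients.

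Let $a'<b'$ be regular points of $[a,b]$ with exactly one level between them. Put
\begin{gather*}
Q=H^*_{\so}(\Lambda^{b'},\Lambda^{a'}),\qquad
V=\bigoplus_{m\in\cW(b')\setminus\cW(a')}W_m,\\
Z'=\operatorname{cone}\big(W(a')\to\cC(\Lambda^{b'})\big).
\end{gather*}
By Theorem \ref{loc}, the finitely generated module $Q$ is torsion. By Theorem
\ref{morse}(2), $r$ exchanges its summands in pairs, so $\ch Q=0$. Since $[a,b]$
misses $X_p$, Theorem \ref{res}(a) shows that no weight occurring in $V$ is
divisible by $p$. So $H(V)$ is torsion, with basis the classes $f_m$.

There are long exact sequences
\begin{gather}
\cdots\to H^j(V)\to H^j(Z')\to H^j(Z(b'))\to H^{j+1}(V)\to\cdots,\label{s1}\\
\cdots\to Q^j\to H^j(Z')\to H^j(Z(a'))\to Q^{j+1}\to\cdots.\label{s2}
\end{gather}
Each $f_m\in H(V)$ is nonzero in $H^*(\Lambda^{b'})$, and $H(\overline{W(a')})$
vanishes in degree $j_m$. So $f_m$ is nonzero in $H(\overline{Z'})$, and
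therefore in $H(Z')$. Thus $H(V)\to H(Z')$ is injective.

As $H(Z(b'))$ is free, \eqref{s1} shows that $H(V)$ is the torsion submodule of
$H(Z')$, with quotient $H(Z(b'))$. As $Q$ is torsion and $H(Z(a'))$ is free,
\eqref{s2} shows that the same torsion submodule is the image of $Q$. We obtain
exact sequences
\[
0\to H^{j-1}(Z(b'))\to H^{j-1}(Z(a'))\to Q^j\to H^j(V)\to0 .
\]
Hence $s(P_{b'}-P_{a'})=(1+s^2)\ch H(V)$. Summing over the levels in $[a,b]$, we
get
\begin{equation}\label{trace}
s\,(P_b-P_a)=(1+s^2)\sum_{m\in\cW(b)\setminus\cW(a)}\epsilon_ms^{j_m}.
\end{equation}

The left side has at most $2K$ nonzero coefficients. By Theorem \ref{res}(a), the
sum on the right contains every weight with $j_m\in[\alpha a+C,\alpha b-C]$. This
interval has length at least $4n(K+1)$. By Lemma \ref{model}(2) it contains the
degrees of at least $2K+1$ essential weights. For each of them, the coefficient
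of $s^{j_m+2}$ on the right is $\epsilon_m$ or $2\epsilon_m$. This contradicts
\eqref{trace}.
\end{proof}

\section{Growth of the Number of Closed Geodesics}\label{results}

If $M'\to M$ is a $k$-sheeted Riemannian covering, every prime closed geodesic of
$M'$ projects to an iterate of a prime closed geodesic of $M$, and at most $k$ of
them lie over the same one. So \eqref{main} for $M'$ implies \eqref{main} for
$M$.

\begin{Theorem}\label{thm}
Let $M$ be a closed connected manifold of dimension $n\ge4$ with finite
fundamental group. Then $\sum_{c\in\cP}1/\ell(c)=\infty$ for every smooth
Riemannian metric on $M$.
\end{Theorem}

\begin{proof}
We may assume that $M$ is simply connected. For $\cQ\subset\cP$ put
$\nu(\cQ)=\sum_{c\in\cQ}1/\ell(c)$, and suppose that $\nu(\cP)<\infty$. Then
$N(T)<\infty$ for all $T$, so the previous sections apply. We shall use two
facts. The elements of $\cQ$ have at most $T\nu(\cQ)$ iterates of length at most
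$T$. The number $\nu(\cP\setminus\cQ)$ can be made arbitrarily small with $\cQ$
finite.

\medskip
\noindent\textbf{Case 1: $M$ is not monogenic.}
Take $\bF=\bQ$ and choose a finite set $\cQ$ with
\[
4nC_G(C_0+1)\,\nu(\cP\setminus\cQ)<\tfrac12 .
\]
Let $T$ be large and $j\in[T,2T]$. By Theorems \ref{gromov} and \ref{morse},
$b_j$ is at most the total dimension in degree $j$ of the local groups of the
orbits with levels at most $2C_GT$.

By Theorem \ref{morse}(3), those orbits which come from $\cP\setminus\cQ$ affect
at most $4nC_GT\,\nu(\cP\setminus\cQ)$ degrees. So some block of $C_0+1$
consecutive degrees in $[T,2T]$ is not affected by them. By Theorem
\ref{morse}(3),(4), the contribution of $\cQ$ to any degree $j\ge2n$ is bounded
independently of $j$. Letting $T\to\infty$ contradicts Lemma \ref{vs}.

\medskip
\noindent\textbf{Case 2: $M$ is monogenic.}
The upper and lower densities of a set $Y\subset(0,\infty)$ are the upper and
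lower limits of $|Y\cap(0,T)|/T$. The set of $t$ for which $[t,t+l]$ contains the
length of an iterate of an element of $\cQ$ has upper density at most
$l\,\nu(\cQ)$. We choose $K$, $R$ and $\eta$ independently of $p$, and we choose
$p$ last.

\smallskip
\emph{Choice of $K$ and $R$.}
Take a finite set $\cQ_0$ with $C\nu(\cP\setminus\cQ_0)<1/4$, and an integer
\[
K\ge C+2+\sum_{c\in\cQ_0}2B(c)\Big(\frac C{\ell(c)}+1\Big).
\]
By Lemma \ref{upper}, for every large $p$ the set $\{t:g_p(t)>K\}$ has upper
density at most $1/4$. The same is true of its dilate $\{a:g_p(a/p)>K\}$. Let $R$
be as in Theorem \ref{jump}.

\smallskip
\emph{Choice of $\eta$.}
Call $a$ \emph{separated} if $a$ and $a+R$ are regular and the levels cut
$[a,a+R]$ into intervals of length at least $\eta$. Take a finite set $\cQ_1$
with $R\nu(\cP\setminus\cQ_1)<1/8$. Outside a set of $a$ of upper density at most
$1/8$, all levels in $[a,a+R]$ come from $\cQ_1$.

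Let $\ell,\ell'$ be lengths of elements of $\cQ_1$. If $\ell/\ell'$ is rational,
distinct points of $\ell\bZ\cup\ell'\bZ$ stay a fixed distance apart. If it is
irrational, then by equidistribution the asymptotic proportion of multiples of
$\ell$ within $\eta$ of $\ell'\bZ$ is at most $2\eta/\ell'$. Also, the set of $a$
for which $a$ or $a+R$ is within $\eta$ of $\ell\bZ$ has density at most
$4\eta/\ell$. So we can fix $\eta>0$ such that the points which are not separated
have upper density at most $1/4$.

\smallskip
\emph{The exceptional set.}
Since $j_m\ge m$, at most $(\alpha T+C+1)/p$ weights divisible by $p$ contribute
to $X_p\cap(0,T)$. Each contributes an interval of length $2(C+1)/\alpha$. Hence
the set $\{a:[a,a+R]\cap X_p\ne\emptyset\}$, which contains $X_p$, has upper
density at most $C_3/p$, where
\[
C_3=CR+2(C+1)+R\nu(\cP).
\]
Fix a prime $p$ so large that the results of Section \ref{abstract} hold and
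\begin{equation}\label{choice}
\frac{C_3}p\le\frac14,\qquad \frac{(K+1)C_3}p\le\frac\eta{8R}.
\end{equation}

\smallskip
\emph{The contradiction.}
For regular $t$ put
\[
\varphi(t)=\min\{g_p(t),K+1\},\qquad \psi(t)=\varphi(t)-\varphi(t/p).
\]
Then $\psi\ge-(K+1)$ everywhere, and $\psi\ge0$ outside $X_p$ by Theorem
\ref{mono}.

Let $G$ be the set of separated points $a$ with $g_p(a/p)\le K$ and
$[a,a+R]\cap X_p=\emptyset$. Its lower density is at least $1/4$. If $a\in G$,
Theorem \ref{jump} gives a regular point of $[a,a+R]$ at which $\psi\ge1$. Since
$\psi$ is constant between levels, $\psi\ge1$ on a subinterval of length at least
$\eta$. Integrating over $a\in G$, we see that $\{\psi\ge1\}$ has lower density
at least $\eta/(4R)$. By \eqref{choice},
\[
\liminf_{T\to\infty}\frac1T\int_0^T\psi(t)\,dt\ \ge\
\frac\eta{4R}-\frac{(K+1)C_3}p\ \ge\ \frac\eta{8R}.
\]
Put $A(T)=T^{-1}\int_0^T\varphi$. The average on the left equals $A(T)-A(T/p)$.
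So $A(p^k)\to\infty$ as $k\to\infty$, which is impossible because $A\le K+1$.
\end{proof}

\begin{Corollary}\label{count}
Under the assumptions of Theorem \ref{thm}, for every $\varepsilon>0$,
\[
\limsup_{T\to\infty}\frac{N(T)\,\log T\,(\log\log T)^{1+\varepsilon}}{T}=\infty .
\]
\end{Corollary}

\begin{proof}
Otherwise $\sum_{c\in\cP}1/\ell(c)=\int_0^\infty N(T)\,T^{-2}\,dT$ would be
finite.
\end{proof}

Combined with known results for infinite groups, Theorem \ref{thm} gives the
following.

\begin{Corollary}\label{linear}
The conclusions of Theorem \ref{thm} and Corollary \ref{count} hold for every
closed connected Riemannian manifold of dimension $n\ge4$ whose fundamental group
embeds in some $GL(k,\mathbb C)$.
\end{Corollary}

\begin{proof}
Suppose that $\nu(\cP)<\infty$. By Theorem \ref{thm}, $\pi_1(M)$ is infinite.
Every nontrivial free homotopy class contains a shortest closed geodesic. So at
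most $1+2T\nu(\cP)$ conjugacy classes are represented by loops of length at most
$T$.

A finitely generated linear group which is not virtually nilpotent has
exponential conjugacy growth \cite{BC,BCLM}. Passing to a finite cover, we may
thus assume that $\pi_1(M)$ is nilpotent, torsion-free and nontrivial. If
$b_1(M)\ge2$, the number of conjugacy classes grows at least quadratically, which
is impossible. So $\pi_1(M)=\bZ$. Then $\liminf N(T)\log T/T>0$ by \cite{BH}, and
$\nu(\cP)=\infty$ after all.
\end{proof}

\section{Examples}\label{examples}

The first example shows which argument applies to some familiar manifolds. The
other two show where the hypotheses are used.

\begin{Example}
The manifolds $S^n$ with $n\ge4$, $\mathbb CP^h$ and $\mathbb HP^h$ with $h\ge2$,
and the Cayley plane fall under Case 2 of the proof of Theorem \ref{thm}. So does
every simply connected closed manifold with the same rational cohomology ring as
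one of them. For $S^5$, for instance, $j_m=4m$, and no two terms on the right of
\eqref{trace} cancel. The manifolds $S^2\times S^2$ and $SU(3)$ fall under Case
1. On all of them \eqref{main} holds for every metric, however degenerate its
closed geodesics are.
\end{Example}

\begin{Example}
Katok's irreversible Finsler metrics on spheres have only finitely many prime
closed geodesics \cite{Zi}, so \eqref{main} fails for them. The identity
$\ch Q=0$ in the proof of Theorem \ref{jump} has no counterpart for these
metrics.
\end{Example}

\begin{Example}\label{ex3}
For $S^3$ we have $j_m=2m$ and $\epsilon_m=(-1)^m$, so no weight is essential.
Over consecutive weights the right side of \eqref{trace} telescopes:
\[
(1+s^2)\sum_{m=k}^{l}(-1)^ms^{2m}=(-1)^ks^{2k}+(-1)^ls^{2l+2}.
\]
No contradiction results, and we do not know whether \eqref{main} holds for every
metric on $S^3$. The same cancellation occurs for $S^2$, where \eqref{main}
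follows from \cite{Hi}.
\end{Example}

\end{document}
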